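\documentclass[reqno]{amsart}
\usepackage{amsthm,amsmath,amssymb,hyperref}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\IP}{\mathbb P}
\newcommand{\T}{\mathcal T}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Sc}{\mathcal S}
\newcommand{\bt}{\mathbf t}
\newcommand{\gr}{\mathsf m}
\newcommand{\pat}{\partial}
\newcommand{\bpat}{\bar\partial}
\newcommand{\Fsc}{F^{\mathrm{sc}}}
\DeclareMathOperator{\Str}{Str}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\diag}{diag}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{crl}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

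\begin{document}

\title[Torsion, solitons and genus one mirror symmetry]{Torsion of Landau--Ginzburg models, solitons and genus one mirror symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compute the BCOV type torsion of Fan and Fang for a holomorphic Morse function on a complete K\"ahler manifold with controlled geometry at infinity. After a local term is removed, the torsion is given by the Hessians at the critical points and by a Fredholm determinant built from the critical values and the intersection numbers of vanishing cycles. This determinant is the tau function of the $tt^*$ equations, as Cecotti and Vafa predicted. We deduce genus one mirror symmetry for all weak Fano toric manifolds: the holomorphic limit of the torsion of the mirror Laurent polynomial is the genus one Gromov--Witten potential.
\end{abstract}

\section{Introduction}

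In this article we compute the analytic torsion of massive Landau--Ginzburg (LG) models, and we show that it is the genus one invariant required by mirror symmetry.

An LG model consists of a complete K\"ahler manifold $(X,g)$ of complex dimension $n$ and a holomorphic function $f$ on $X$. It is \emph{massive} if $f$ is a Morse function. Let $\Delta_f$ be the Laplacian of $\bpat_f=\bpat+df\wedge$, let $N$ be the degree of forms, and put
\begin{equation}\label{eq:F}
F(t)=\tfrac12\Str\big((N-n)^2e^{-t\Delta_f}\big).
\end{equation}
For quasi-homogeneous polynomials, Fan and Fang \cite{FF} defined a torsion $T^2(f)$, whose logarithm is the zeta regularization of $-\int_0^\infty F(t)\,dt/t$. Their aim was to give the LG B-model a genus one invariant like the BCOV torsion of a Calabi--Yau (CY) manifold. They asked how $T^2$ varies with the metric, whether the theory extends to general systems $(X,g,f)$, and whether $T^2$ matches the BCOV torsion under the LG/CY correspondence.

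Tang and Yan \cite{TY2} recently answered the last question, up to a constant, for homogeneous polynomials of degree $n$. For massive models, the closest result is Tang's formula \cite{Ta} for $\pat\bpat\log T^2$ along deformations of a homogeneous polynomial. It leaves a pluriharmonic function undetermined. Physics suggests much more. Cecotti and Vafa \cite{CV1} argued that the tau function of the $tt^*$ equations of a massive model is a generalized Ray--Singer torsion. Mirror symmetry suggests that the torsion should count elliptic curves. We prove theorems of both kinds.

We work with the \emph{admissible} systems of Definition \ref{df:adm}. They include convenient nondegenerate Laurent polynomials, lower order deformations of isolated quasi-homogeneous singularities, and Lefschetz pencils on arbitrary projective manifolds with a smooth fibre removed, each with a suitable metric. We define a torsion $\T(X,g,f)$ by removing from $F$ the first terms of its semiclassical expansion (Definition \ref{df:T}). It differs from $T^2$ by a local term whenever $T^2$ is defined, and it equals $T^2$ for homogeneous polynomials.

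Let $u_1,\dots,u_\mu$ be the values of $f$ at its critical points. Suppose for the moment that they are distinct and that no three are collinear. For $p\ne q$ put
$$
\ell_{pq}=(u_p-u_q)\R_{>0},\qquad \xi_{pq}(z)=\exp\Big(\frac{u_q-u_p}{z}+z(\bar u_q-\bar u_p)\Big).
$$
Let $m_{pq}\in\Z$ be the soliton number from $p$ to $q$. This is the intersection number of the two vanishing cycles over the segment $[u_p,u_q]$, with the sign fixed in Section \ref{sec:tau}. Define a trace class operator on $\bigoplus_{p\neq q} L^2(\ell_{pq})$ by
\begin{equation}\label{eq:Kintro}
(K\phi)_{pq}(z)=\sum_{k\neq q}\frac{m_{qk}}{2\pi i}\int_{\ell_{qk}}\frac{\xi_{pq}(z)^{1/2}\,\xi_{qk}(z')^{1/2}}{z'-z}\,\phi_{qk}(z')\,dz'.
\end{equation}
Section \ref{sec:tau} defines $K$ for any configuration of critical values.

\begin{thm}[Section \ref{sec:main}]\label{thm:main}
Let $(X,g,f)$ be admissible and let $f$ be a Morse function with $\mu$ critical points. Then $0<\det(1-K)\le1$, and
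$$
\T(X,g,f)^{(-1)^n}=\frac{e^{n\mu\zeta'(-1)}}{\det(1-K)}\prod_{p=1}^\mu\big|\det\nabla df(p)\big|_g^{1/12},
$$
where $\zeta$ is the Riemann zeta function.
\end{thm}

This is a Cheeger--M\"uller theorem for the BCOV type torsion: the left side is spectral, and the right side is Morse theoretic. It proves the quantum mechanical form of the prediction of Cecotti and Vafa, and it supplies the Hessian factor and the constant. It gives the exact variation of the torsion with the metric (Corollary \ref{crl:metric}). It also computes the original invariant $T^2$ of a homogeneous singularity from any morsification by terms of lower degree (Corollary \ref{crl:hom}).

Now let $M$ be a smooth projective toric variety of dimension $n$ with $-K_M$ nef. Let $f_\bt$ be its mirror Laurent polynomial, parametrized through the mirror map by $\bt\in H^2(M,\C)$ near the large radius limit. Let
$$
F_1^M(\bt)=-\frac1{24}\int_Mc_{n-1}(M)\cup\bt+\sum_{\beta\ne0}N_{1,\beta}\,e^{\langle\bt,\beta\rangle}
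$$
be the genus one Gromov--Witten potential. The function $\T(f_\bt)$ is real analytic on a dense open set, so we may treat $\bt$ and $\bar\bt$ as independent variables.

\begin{thm}[Section \ref{sec:mirror}]\label{thm:mirror}
For $\bt$ in a dense open set and every K\"ahler class $\omega$,
$$
\lim_{\lambda\to+\infty}(\pat\log\T)(\bt,\bar\bt-\lambda\omega)=2(-1)^n\,dF_1^M(\bt).
$$
\end{thm}

This is the holomorphic limit prescribed in \cite{BCOV}, with an LG model in place of the mirror CY manifold. For $M=\IP(K_S\oplus\mathcal O)$, it recovers from the torsion all genus one invariants of the local CY threefold over a toric del Pezzo surface $S$.

\begin{rem}
For quasi-homogeneous polynomials with unequal weights we use a cone metric, since the Euclidean metric is in general not admissible. Theorem \ref{thm:mirror} concerns the potential on $H^2(M)$, as does the BCOV conjecture. We do not treat the two-dimensional field theory of \cite{CV1}.
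\end{rem}

The proof of Theorem \ref{thm:main} compares both sides along the ray $rf$, $r\geq1$. Their logarithms satisfy the same second order equation in $r$, up to a polynomial, and they have the same asymptotics as $r\to\infty$. The polynomial is therefore zero, and no local index density has to be computed.

Section 2 reviews earlier work, and Section 3 collects preliminaries. Section 4 proves a heat kernel expansion that is uniform in $r$. Section 5 defines $\T$ and studies its dependence on $r$. Section 6 treats the Fredholm determinant. Sections 7 and 8 prove the two theorems.

\section{Background}

The theorem of Cheeger and M\"uller \cite{Ch,Mu} identifies the Ray--Singer torsion with a combinatorial invariant. Bismut and Zhang \cite{BZ} reproved and extended it by the Witten deformation. Their formula involves the gradient lines of a Morse function and a local integral. The idea of isolating the constant term of a large parameter expansion, without computing the other terms, is due to Burghelea, Friedlander and Kappeler \cite{BFK}. For a holomorphic Morse function all critical points have index $n$, and the Ray--Singer weight $N$ gives no information. The weight $N^2$ sees the gradient lines of all the functions $\re(f/z)$ at once.

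For CY manifolds, the BCOV torsion was made into an invariant by Fang, Lu and Yoshikawa \cite{FLY} in dimension three. The genus one mirror conjecture for hypersurfaces in projective space follows from \cite{FLY,Zi,EFM}. On the LG side, the spectral and Hodge theory of $\Delta_f$ is due to Fan \cite{Fa}; see also Li and Wen \cite{LW}. Heat kernel expansions were obtained in \cite{FF,Ta} and by Dai and Yan \cite{DY}. We need an expansion for $r\le t^{-1}$, beyond the range $r\le t^{-1/2}$ of local index theory, and we prove it here.

The relation between the massive $tt^*$ equations, soliton numbers and a Riemann--Hilbert problem goes back to Dubrovin \cite{Du} and to Cecotti and Vafa \cite{CV2}. Sabbah \cite{Sa} proved the corresponding purity theorem for tame algebraic functions. Periods of harmonic forms over thimbles were studied in \cite{TY1}. Tau functions were introduced in \cite{SMJ,JMU}, and Fredholm determinants of Cauchy type kernels are a standard way to express them \cite{HI}. Their interpretation as determinants of massive operators in the plane \cite{SMJ,Pa} is the closest precedent for the case $n=1$ of Theorem \ref{thm:main}.

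In the semisimple case, the genus one potential is determined by genus zero data \cite{Gi2,DZ,Te}. Coates and Iritani \cite{CI2} showed that the complex conjugate polarization turns such potentials into solutions of the holomorphic anomaly equation. Formula \eqref{eq:varpi} below shows that the analytic torsion is a potential of this kind. The limit taken in Section 8 follows Iritani's analysis of $tt^*$ geometry near the large radius limit \cite{Ir2}.

\section{Preliminary}

\subsection{Admissible systems}

All norms are induced by the Riemannian metric $g$. Thus $|dx_i|^2=2$ for the complex coordinates of Euclidean $\C^n$. Put
$$
V=|df|^2,\qquad w=(1+V)^{1/2}.
$$
The positive constants $c,C$ may change from line to line.

\begin{df}\label{df:adm}
The system $(X,g,f)$ is \emph{admissible} if $w$ is proper and there is a continuous function $\rho:X\to[1,\infty)$ with the following properties, uniformly in $x\in X$.
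\begin{enumerate}
\item There is a holomorphic open embedding $\psi_x$ of the unit ball of $\C^n$ into $X$, with $\psi_x(0)=x$, such that $\rho(x)^{-2}\psi_x^*g$ is equivalent to the Euclidean metric and has bounded derivatives of each order.
\item $|f\circ\psi_x|\le C\rho(x)w(x)$.
\item $\rho\le Cw$, and $\int_X\rho^{-2n}w^{-\delta}\,dv_g<\infty$ for every $\delta>0$.
\end{enumerate}
\end{df}

Normal coordinates then exist on $B(x,c\rho(x))$. Let $R$ be the curvature tensor. On this ball, Cauchy's estimates give
\begin{equation}\label{eq:bounds}
|\nabla^kR|\le C_k\rho(x)^{-2-k},\qquad|\nabla^kf|\le C_k\rho(x)^{1-k}w(x)\qquad(k\ge0).
\end{equation}
So $X$ has bounded geometry, and the system is strongly tame in the sense of \cite{Fa}. Also $|f|\le Cw^2$ and $\int_Xw^{-2n-1}dv_g<\infty$. Nonzero multiples of $f$ are again admissible.

\begin{ex}\label{ex:adm}
The following systems are admissible.

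(1) A polynomial of degree $d\ge2$ on Euclidean $\C^n$ whose top degree part has an isolated critical point. Take $\rho=(1+|x|^2)^{1/2}$. Then $w$ is comparable to $\rho^{d-1}$.

(2) A quasi-homogeneous isolated singularity with weights $q_i$, plus terms of lower weight. Let $\rho=1$ on the unit sphere and $\rho(\lambda^{q_1}x_1,\dots,\lambda^{q_n}x_n)=\lambda^{1/2}\rho(x)$ for $\lambda>0$. Use the K\"ahler cone metric $i\pat\bpat\rho^2$, and modify it and $\rho$ near the origin. Then $w$ is comparable to $\rho$ and $|f|\le C\rho^2$.

(3) A convenient nondegenerate Laurent polynomial on $(\C^*)^n$ with the metric $\sum|d\log x_i|^2$. Take $\rho=1$. Then $w$ is comparable to the sum of the absolute values of the vertex monomials; compare \cite[Proposition 2.47]{Fa}.

(4) Let $f:\bar X\to\IP^1$ be a nonconstant holomorphic map on a compact K\"ahler manifold $(\bar X,\omega_0)$, with $\infty$ a regular value. Take $X=f^{-1}(\C)$, the K\"ahler form $\omega_0+i(1+|f|^2)^{-1}df\wedge d\bar f$, and $\rho=1$. The ends are asymptotically cylindrical, and $w$ is comparable to $1+|f|$.
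\end{ex}

\subsection{Hodge theory}

Put $\pat_f=\pat+d\bar f\wedge$. Brackets denote supercommutators. The K\"ahler identities \cite{Fa} say that $\bpat_f^2=\pat_f^2=0$ and
\begin{equation}\label{eq:susy}
[\bpat_f,\pat_f]=[\bpat_f,\pat_f^*]=0,\qquad[\bpat_f,\bpat_f^*]=[\pat_f,\pat_f^*]=\Delta_f.
\end{equation}
For $r>0$,
$$
\Delta_{rf}=\tfrac12\nabla^*\nabla+\mathcal R+rL+r^2V,
$$
where $\mathcal R$ is a curvature term and $L$ is linear in $\nabla df$ and its conjugate. Since $|L|\le Cw$,
\begin{equation}\label{eq:lower}
\Delta_{rf}\ge\tfrac12\nabla^*\nabla+\tfrac12r^2V-Cr\qquad(r\ge1).
\end{equation}
Hence the spectrum is discrete.

We have $|\nabla^kw|\le C_kw$. Applying \eqref{eq:lower} to $w^l\alpha$ and using elliptic regularity, one finds that the domain of $\Delta_{rf}^k$ consists of the forms $\alpha$ with $w^l\nabla^i\alpha\in L^2$ for $i+l\le2k$. Let $\Sc$ be the intersection of these domains. It is independent of $r$, and it consists of bounded smooth forms. It is preserved by $f$, $\bar f$ and the operators in \eqref{eq:susy}. Since a negative power of $w$ is integrable, $e^{-t\Delta_{rf}}$ remains of trace class after composition with any product of these operators. This justifies the cyclic permutations of traces and the uses of Duhamel's formula below.

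Let $\Hc=\ker\Delta_f$, and let $U:\Hc\to\Hc$ be multiplication by $f$ followed by orthogonal projection. Suppose that $f$ is Morse. At each critical point $p$, fix holomorphic coordinates $y$ with
\begin{equation}\label{eq:morse}
f=u_p-\tfrac12\textstyle\sum_iy_i^2.
\end{equation}
Let $\ev'_p(\alpha)$ and $\ev''_p(\alpha)$ be the coefficients of $dy_1\cdots dy_n$ and $d\bar y_1\cdots d\bar y_n$ in $\alpha(p)$. Write $u=\diag(u_p)$.

\begin{lm}\label{lm:hodge}
If the critical points of $f$ are isolated, then $\Hc$ consists of $n$-forms, and $\dim\Hc$ is the total Milnor number $\mu$. If $f$ is Morse, then $\ev',\ev'':\Hc\to\C^\mu$ are isomorphisms, and
$$
\ev'\,U=u\,\ev',\qquad\ev''\,U^*=\bar u\,\ev''.
$$
\end{lm}

\begin{proof}
We recall the argument; compare \cite{Fa,LW}. Off the critical set, let $\mathbf v$ be the $(1,0)$ vector field of least norm with $\mathbf v f=1$, and let $\iota$ be contraction with $\mathbf v$. Then $[\bpat_f,\iota]=1+[\bpat,\iota]$, and the last term is a nilpotent bundle map. So $h=\iota[\bpat_f,\iota]^{-1}$ satisfies $[\bpat_f,h]=1$.

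Let $\chi$ vanish near the critical points and equal $1$ outside a compact set. Then $\chi h$ has bounded derivatives, and $1-[\bpat_f,\chi h]$ is a compactly supported bundle map. Hence $\Sc$ and the complex of all smooth forms have the same $\bpat_f$-cohomology. The first is $\Hc$. The second is the hypercohomology of the Koszul complex $(\Omega^\bullet,df\wedge)$, which is $\bigoplus_p\Omega^n_p/df\wedge\Omega_p^{n-1}$ in degree $n$ and zero otherwise.

In the Morse case this identification is $\ev'$, which vanishes on $\bpat_f$-exact forms. For $\alpha\in\Hc$ the form $f\alpha-U\alpha$ is $\bpat_f$-exact, so $\ev'U=u\ev'$. Complex conjugation preserves $\Hc$ and gives the statements about $\ev''$.
\end{proof}

\subsection{The harmonic oscillator}

Let $f$ be a nondegenerate quadratic form on Euclidean $\C^n$, and let $\omega_1,\dots,\omega_n$ be the singular values of $\nabla df$. In general we write $|\det\nabla df|_g$ for the product of these singular values. For $n=1$, the eigenvalues on $0$-forms and on $2$-forms are $\omega_1(k+l+1)$ with $k,l\ge0$ \cite[Section 4]{FF}. So $\Str e^{-t\Delta_f}=-1$ and $\Str((N-1)e^{-t\Delta_f})=0$. Taking tensor products, we get for every $n$
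\begin{equation}\label{eq:osc}
F(t)=(-1)^{n-1}\sum_i\frac1{4\sinh^2(\omega_it/2)}=(-1)^{n-1}\sum_i\Big(\frac1{\omega_i^2t^2}-\frac1{12}\Big)+O(t^2).
\end{equation}
The corresponding zeta function is $(-1)^{n-1}\zeta(\sigma-1)\sum_i\omega_i^{-\sigma}$.

\section{Expansion of the heat kernel}

\subsection{A uniform parametrix}

Fix $a_0>0$ with $8a_0|f|\le w^2$. We consider
$$
D=\Delta_{rf}+r^2(af+b\bar f),\qquad r\ge1,\quad a,b\in\C,\quad|a|,|b|\le a_0r^{-2}.
$$
Its scalar potential is $r^2W$, where $W=V+af+b\bar f$. By \eqref{eq:lower}, $D$ is a holomorphic family of m-sectorial operators with $\re D\ge-Cr$. So $\|e^{-tD}\|\le C$ for $rt\le1$. This is the only a priori estimate that we use. For $x\in X$ put
$$
s=r^2t,\qquad\epsilon=\frac{\sqrt t\,(1+\sqrt s)}{\rho(x)},\qquad\nu=(1+sV(x))^{1/2}.
$$
If $rt\le1$, then $\epsilon\le2$ and $|e^{-sW(x)}|\le Ce^{-\nu^2/2}$.

\begin{prop}\label{prop:heat}
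There are endomorphisms $\beta_i$ of the bundle of forms with the following properties. They are polynomials in $\sqrt s,a,b$, and their coefficients are universal polynomials in the covariant derivatives of $R,f,\bar f$. For all $i,j,k\ge0$, uniformly in $x,r,a,b$ and $0<t\le1/r$,
\begin{gather}
|e^{-sW}\beta_i|\le C\rho^{-i}(1+\sqrt s)^i\nu^{-j},\label{eq:beta}\\
\Big|e^{-tD}(x,x)-t^{-n}e^{-sW}\sum_{i<k}t^{i/2}\beta_i\Big|\le Ct^{-n}\epsilon^k\nu^{-j}.\label{eq:rem}
\end{gather}
If $s\le1$, then \eqref{eq:beta} also holds for $|a|,|b|\le(\rho(x)\sqrt s)^{-1}$.
\end{prop}

\begin{proof}
\emph{Step 1: the formal solution.} Use normal coordinates $y$ at $x$, and trivialize the forms by radial parallel transport. Put $y=\sqrt t\,\eta$ and expand in $\sqrt t$ at fixed $s$ and $\eta$:
$$
t\big(D-r^2W(x)\big)\sim-\tfrac12\pat_\eta^2+\sum_{l\ge1}t^{l/2}D_l.
$$
Here $D_l$ is a differential operator in $\eta$ whose coefficients are polynomials in $\eta$ and $\sqrt s$. By \eqref{eq:bounds}, each term of $t^{l/2}D_l$ is bounded, apart from its monomial in $\eta$ and $\pat_\eta$, by $C(\sqrt t/\rho)^l$ times one of the following quantities at $x$:
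\begin{itemize}
\item $1$, for the terms coming from $\nabla^*\nabla$ and $\mathcal R$;
\item $\sqrt s\,w$, for those coming from $L$;
\item $s\,w|df|$ if $l=1$, and $sw^2$ if $l\ge2$, for those coming from $V$;
\item $s(|a|+|b|)\rho w$, for those coming from $af+b\bar f$.
\end{itemize}
We have $\sqrt s\,|df|\le\nu$ and $\sqrt s\,w\le(1+\sqrt s)\nu$. The last quantity in the list is $O(\nu^2)$ in both ranges of $a,b$. So every term is $O(\epsilon^l\nu^2)$. The same bound, multiplied by a power of $1+|\eta|$, holds for the Taylor remainder of order $l$ on $|y|\le c\rho(x)$.

We seek a formal solution of $(\pat_t+D)P=0$ of the form
$$
P=(2\pi t)^{-n}e^{-|\eta|^2/2-sW(x)}\sum_{i\geq0}t^{i/2}q_i(\eta,\sqrt s),\qquad q_0=1.
$$
At order $i$, the equation prescribes the image of the coefficient of $s^{l/2}$ in $q_i$ under
$$
\tfrac12\big(i+l+\eta\cdot\pat_\eta-\pat_\eta^2\big),
$$
in terms of $q_0,\dots,q_{i-1}$. For $i>0$ this operator is invertible on polynomials in $\eta$. By induction the $q_i$ exist, and each term of $t^{i/2}q_i$ has coefficient $O(\epsilon^i\nu^{2i})$.

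\emph{Step 2: the error in $L^2$.} Let $P_k(t)$ be the sum over $i<k$, multiplied by a cutoff function of $y/\rho(x)$ supported in the coordinate ball. Where this cutoff is not $1$, we have $1\le C\epsilon|\eta|$. The factor $e^{-sW(x)}$ absorbs all powers of $\nu$. Therefore
$$
\|P_k(t)\|_{L^2}\le Ct^{-n/2}\nu^{-j},\qquad\|(\pat_t+D)P_k(t)\|_{L^2}\le Ct^{-n/2-1}\epsilon^k\nu^{-j}.
$$
As $t\to0$, $P_k(t)$ tends to the delta function at $x$. For $t'\le t$ we have $\epsilon(t')\le(t'/t)^{1/2}\epsilon(t)$ and $\nu(t')\ge(t'/t)^{1/2}\nu(t)$. So if $k>n+j$, Duhamel's formula gives
$$
\|e^{-tD}(\cdot,x)-P_k(t)\|_{L^2}\le C\int_0^t\|(\pat_t+D)P_k(t')\|_{L^2}\,dt'\le Ct^{-n/2}\epsilon^k\nu^{-j}.
$$

\emph{Step 3: the diagonal.} The adjoint $D^*$ has the same form as $D$, and
$$
e^{-tD}(x,x)=\int_Xe^{-tD^*/2}(y,x)^*\,e^{-tD/2}(y,x)\,dv_g(y).
$$
Replace both factors by their parametrices. By Step 2 the error is $O(t^{-n}\epsilon^k\nu^{-j})$. Expand the volume density in $\sqrt t$, remove the cutoff, and evaluate the Gaussian integrals in $\eta$. This defines $\beta_i$, with $|t^{i/2}\beta_i|\le C\epsilon^i\nu^{2i}$. It proves \eqref{eq:beta}, and \eqref{eq:rem} for large $k$. Smaller $k$ then follow from \eqref{eq:beta}.

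In the second range of $a,b$, we have $|e^{-sW}|\le Ce^{-\nu^2+C\nu}$, so \eqref{eq:beta} holds there too.
\end{proof}

\subsection{The semiclassical part}

Take $a=b=0$, and write $F(t,r)$ for \eqref{eq:F} with $f$ replaced by $rf$. Define
\begin{equation}\label{eq:Fsc}
F_i(s)=\tfrac12\int_Xe^{-sV}\str\big((N-n)^2\beta_i\big)\,dv_g,\qquad\Fsc(t,r)=\sum_{i=0}^{2n}t^{i/2-n}F_i(r^2t).
\end{equation}
The $\beta_i$ depend on $s$ and $f$ only through $\sqrt s f$. So $\Fsc(t,r)$ is the function $\Fsc(t):=\Fsc(t,1)$ attached to $rf$.

For $s\le1$ we have $\nu\ge\sqrt s\,w$, and Definition \ref{df:adm}(3) gives
\begin{equation}\label{eq:small}
\int_X\rho^{-2n}\nu^{-1}dv_g\le Cs^{-1/4}\qquad(s\le1).
\end{equation}
If $f$ is Morse, the zeros of $V$ are nondegenerate minima, and
\begin{equation}\label{eq:large}
\int_X\nu^{-2n-1}dv_g\le Cs^{-n}\qquad(s\ge1).
\end{equation}

\begin{lm}\label{lm:sc}
For any admissible system, $|F(t)-\Fsc(t)|\le Ct^{1/4}$ on $(0,1]$. If $f$ is Morse, then
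\begin{equation}\label{eq:unif}
|F(t,r)-\Fsc(t,r)|\le C(rt)^{1/4}\qquad(r\ge1,\ rt\le1),
\end{equation}
and there are constants $c_i$ with
\begin{equation}\label{eq:laplace}
F_i(s)=s^{i/2-n}\big(c_i+O(s^{-1/2})\big)\qquad(s\geq1).
\end{equation}
\end{lm}

\begin{proof}
Integrate \eqref{eq:rem} with $k=2n+1$. If $s\le1$, then \eqref{eq:small} bounds the result by $Ct^{1/2}s^{-1/4}\le Ct^{1/4}$. If $s\ge1$, then $\epsilon\le2rt$, and \eqref{eq:large} bounds it by $Ct^{-n}(rt)^{2n+1}s^{-n}=Crt$.

By Laplace's method, $F_i(s)$ has an asymptotic expansion in integer powers of $s^{-1/2}$. By \eqref{eq:beta} and \eqref{eq:large}, it is $O(s^{i/2-n})$. This gives \eqref{eq:laplace}.
\end{proof}

\section{The torsion and its dependence on the coupling}

\subsection{Definition of the torsion}

Let $f$ be Morse. By Lemma \ref{lm:hodge}, $F(t)$ decays exponentially as $t\to\infty$, while $\Fsc(t)=c_{2n}+O(t^{-1/2})$. Hence
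$$
Z(\sigma)=\frac1{\Gamma(\sigma)}\int_0^\infty\big(F(t)-\Fsc(t)\big)t^{\sigma-1}dt
$$
converges for $-\frac14<\re\sigma<0$. It extends holomorphically to $\sigma=0$, with $Z(0)=c_{2n}$.

\begin{df}\label{df:T}
The \emph{torsion} $\T(f)=\T(X,g,f)$ is defined by $\log\T=-Z'(0)$.
\end{df}

Explicitly, with Euler's constant $\gamma_E$,
\begin{equation}\label{eq:T}
-\log\T=\gamma_Ec_{2n}+\int_0^1(F-\Fsc)\frac{dt}t+\int_1^\infty(F-\Fsc+c_{2n})\frac{dt}t.
\end{equation}
By dominated convergence, $\T(rf)$ is continuous in $r\ge1$.

\begin{rem}\label{rem:FF}
By \eqref{eq:susy}, the operators $1$ and $N$ have supertrace zero on each nonzero eigenspace. So the second zeta function of \cite{FF} is $\Gamma(\sigma)^{-1}\int_0^\infty F(t)t^{\sigma-1}dt$. Thus it equals $Z+Z_{\rm loc}$, where
$$
\Gamma(\sigma)Z_{\rm loc}(\sigma)=\int_0^1\Fsc(t)t^{\sigma-1}dt+\int_1^\infty\Fsc(t)t^{\sigma-1}dt
$$
and the two integrals are continued separately. So $T^2$ is defined exactly when $Z_{\rm loc}$ continues to a function regular at $0$. In that case
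$$
\log T^2=\log\T-Z_{\rm loc}'(0).
$$
The last term comes from the local densities in \eqref{eq:Fsc} and involves no spectral data.

Let $f_0$ be homogeneous on Euclidean $\C^n$, with an isolated critical point. By scaling, $F_i(s)$ is a multiple of $s^{(i/2-n)/(d-1)}$, where $d=\deg f_0$. So Definition \ref{df:T} applies with $c_{2n}=F_{2n}$. Moreover $Z_{\rm loc}=0$, and hence $\T(f_0)=T^2(f_0)$.
\end{rem}

\subsection{The anomaly equation}

For $\lambda\in\C^*$ write $\Delta=\Delta_{\lambda f}$, and put
$$
J(t)=\int_0^t\Str\big(fe^{-(t-t')\Delta}\bar fe^{-t'\Delta}\big)dt'.
$$
The next identity is Tang's transgression formula \cite{Ta}. We include a proof in our setting.

\begin{lm}\label{lm:trans}
The function $F$ attached to $\lambda f$ satisfies $\pat_\lambda\pat_{\bar\lambda}F=-tJ''(t)$.
\end{lm}

\begin{proof}
Put $A=\bpat_{\lambda f}$ and $B=\pat_{\lambda f}$. The operators $A$ and $B^*$ commute with $f$, and
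\begin{gather*}
\pat_{\bar\lambda}B=[A,\bar f],\qquad\pat_{\bar\lambda}A^*=-[B^*,\bar f],\\
\pat_\lambda\Delta=[A^*,[B,f]],\qquad\pat_{\bar\lambda}\Delta=[B^*,[A,\bar f]].
\end{gather*}
If $Q$ is odd and commutes with $\Delta$, then
$$
\Str(P[Q,P']e^{-t\Delta})=-(-1)^{|P|}\Str([Q,P]P'e^{-t\Delta}).
$$
Since $[B,[A^*,(N-n)^2]]=-2BA^*$, two applications of this rule give
$$
\pat_\lambda F=-t\Str(fBA^*e^{-t\Delta}).
$$
Apply $\pat_{\bar\lambda}$ to the last supertrace. The variations of $B$ and $A^*$ contribute $-\Str(f\bar f\Delta e^{-t\Delta})$ and $-\Str(f\Delta\bar fe^{-t\Delta})$ respectively. Since $[A,[B^*,fBA^*]]=f\Delta^2$, the variation of the heat operator contributes
$$
\int_0^t\Str\big(f\Delta^2e^{-(t-t')\Delta}\bar fe^{-t'\Delta}\big)dt'.
$$
These three terms add up to $J''(t)$.
\end{proof}

Let $U_r$ be the compression of multiplication by $f$ to $\ker\Delta_{rf}$.

\begin{prop}\label{prop:ode}
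Let $f$ be Morse. There is a polynomial $P$ such that, as distributions on $(1,\infty)$,
$$
(r\pat_r)^2\log\T(rf)=4(-1)^nr^2\tr(U_rU_r^*)+P(r).
$$
\end{prop}

\begin{proof}
Multiplying $(k,l)$-forms by $e^{ik\theta}$ conjugates $\Delta_{\lambda f}$ to $\Delta_{e^{i\theta}\lambda f}$. So $F$ depends only on $r=|\lambda|$, and Lemma \ref{lm:trans} reads $(r\pat_r)^2F=-4r^2tJ''$. Split each heat operator in $J$ into the harmonic projection and an exponentially small part. This shows that $J'(t)\to(-1)^n\tr(U_rU_r^*)$ as $t\to\infty$, locally uniformly in $r$. Hence $I(t,r)=\int_t^\infty F(t',r)\,dt'/t'$ satisfies
\begin{equation}\label{eq:I}
(r\pat_r)^2I=4r^2J'(t)-4(-1)^nr^2\tr(U_rU_r^*).
\end{equation}

Call a function of $(t,r)$ \emph{scaling} if it has the form $\sum_{k=0}^{2n+2}t^{-k/2}E_k(r^2t)$ with smooth $E_k$. This class is stable under $r\pat_r$, $t\pat_t$ and dilations of $t$. It is annihilated by
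$$
\mathcal D=\prod_{k=0}^{2n+2}(r\pat_r-2t\pat_t-k).
$$
Below, $o(1)$ refers to $t\to0$, locally uniformly in $r$. The function $\int_t^\infty(\Fsc-c_{2n})\,dt'/t'$ is scaling. So \eqref{eq:T} gives
\begin{equation}\label{eq:Q1}
\log\T(rf)=-I(t,r)-c_{2n}\log t+Q_1(t,r)+o(1),
\end{equation}
with $Q_1$ scaling.

We claim that
\begin{equation}\label{eq:Q2}
r^2J(t)/t=Q_2(t,r)+o(1),
\end{equation}
with $Q_2$ scaling. By Duhamel's formula,
$$
r^2J(t)/t=(st)^{-1}\,\pat_a\pat_b\big|_{a=b=0}\Str e^{-tD}.
$$
Insert \eqref{eq:rem} with $k=2n+6$. By Cauchy's estimate in $a,b$ and by \eqref{eq:small}, the remainder contributes $O((st)^{-1}t^3s^{-1/4})=o(1)$. The terms with $i\le2n+2$ are scaling. For the other terms, use Cauchy's estimate at each $x$ on the polydisc of radius $(\rho(x)\sqrt s)^{-1}$. It gives
$$
|\pat_a\pat_b(e^{-sW}\beta_i)|\le Cs\rho^{2-i}\nu^{-1}\qquad\text{at }a=b=0.
$$
So each term with $i\ge2n+3$ contributes $O(t^{1/2}s^{-1/4})=o(1)$. This proves \eqref{eq:Q2}.

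Let $P(r)$ be the distribution defined by the equation in the statement. Since $r^2J'=(1+t\pat_t)(r^2J/t)$, equations \eqref{eq:I}--\eqref{eq:Q2} give
$$
P(r)=(r\pat_r)^2\big(Q_1+o(1)\big)-4(1+t\pat_t)\big(Q_2+o(1)\big).
$$
Replace $t$ by $\delta t$ and let $\delta\to0$. Then $P(r)$ is a limit of scaling functions, as a distribution in $(t,r)$. So $\mathcal DP=0$. As $P$ does not depend on $t$, this means $\prod_k(r\pat_r-k)P=0$. Thus $P$ is a polynomial.
\end{proof}

\subsection{The large coupling limit}

\begin{prop}\label{prop:limit}
Let $f$ be Morse. As $r\to\infty$,
$$
(-1)^n\log\T(rf)=n\mu\zeta'(-1)+\frac1{12}\sum_p\log\big|\det\nabla d(rf)(p)\big|_g+o(1).
$$
\end{prop}

\begin{proof}
Put $\vartheta=rt$. We use the harmonic approximation \cite{Si,Sh}. In each degree, the $k$-th eigenvalue of $\Delta_{rf}/r$ converges to the $k$-th eigenvalue of the direct sum of the oscillators at the critical points. Its proof by localization applies on $X$, because $r^2V+rL\ge cr^{6/5}$ at distance at least $r^{-2/5}$ from the critical points, for large $r$.

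By \eqref{eq:rem} with $k=0$ and by \eqref{eq:large}, $\Tr e^{-\vartheta\Delta_{rf}/r}$ stays bounded as $r\to\infty$, for each $\vartheta>0$. Therefore $F(\vartheta/r,r)$ converges to $F^{\rm osc}(\vartheta)$, the sum of the functions \eqref{eq:osc} over the critical points. The oscillators have no kernel outside degree $n$. So $|F(\vartheta/r,r)|\le Ce^{-c\vartheta}$ for $\vartheta\ge1$ and large $r$.

By \eqref{eq:laplace}, for $r\vartheta\geq1$,
$$
\Fsc(\vartheta/r,r)=\sum_{i=0}^{2n}\vartheta^{i-2n}\big(c_i+O((r\vartheta)^{-1/2})\big).
$$
Letting $r\to\infty$ in \eqref{eq:unif}, we find $F^{\rm osc}(\vartheta)-\sum c_i\vartheta^{i-2n}=O(\vartheta^{1/4})$. So $\sum c_i\vartheta^{i-2n}$ is the polar and constant part of $F^{\rm osc}$ at $0$. In particular $c_{2n}=(-1)^nn\mu/12$.

Write the function $Z$ of $rf$ as $r^{-\sigma}Z_r(\sigma)$, where $Z_r$ is the same integral taken in the variable $\vartheta$. We apply dominated convergence to formula \eqref{eq:T} for $Z_r'(0)$. The integrand is $O(\vartheta^{1/4})$ on $(0,1]$ and $O(\vartheta^{-1/2})$ on $[1,\infty)$, uniformly for large $r$. So $Z_r'(0)$ converges to the derivative at $0$ of
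$$
(-1)^{n-1}\zeta(\sigma-1)\sum_{p,i}\omega_{p,i}^{-\sigma},
$$
where the $\omega_{p,i}$ are the singular values of $\nabla df(p)$. Since $\log\T(rf)=c_{2n}\log r-Z_r'(0)$ and $\zeta(-1)=-1/12$, the result follows.
\end{proof}

\section{Thimbles and the tau function}\label{sec:tau}

Throughout this section $f$ is Morse.

\subsection{Stokes data}

We use the vector field $\mathbf v$ from the proof of Lemma \ref{lm:hodge} to lift paths in $\C$ to $X$. It is bounded away from the critical points, so $f$ is a locally trivial fibration over its regular values. By \eqref{eq:bounds},
\begin{equation}\label{eq:flow}
|\nabla\mathbf v|\le C(\rho w)^{-1}\le C|f|^{-1}\qquad\text{where $|f|$ is large}.
\end{equation}
So transport along rays and circles distorts lengths at most polynomially in $|f|$. Consider a compact chain with boundary in $\{\re(f/z)\ll0\}$. Its boundary can be transported to infinity, and the resulting chain has polynomial volume growth. The same holds for homologies. Hence a closed $n$-form that is bounded by $Ce^{c\re(f/z)}$ on $\{\re(f/z)\le0\}$ has well defined periods on $H_n(X,\re(f/z)\ll0)$.

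The \emph{Stokes rays} are the rays $\ell_{pq}=(u_p-u_q)\R_{>0}$ with $u_p\ne u_q$. Suppose that $e^{i\theta}$ lies on none of them. In the coordinates \eqref{eq:morse}, take a small ball in $e^{i\theta/2}\R^n$, with the orientation of $\R^n$. Transport its boundary along $u_p-e^{i\theta}\R_{>0}$. This gives the \emph{thimble} $\Gamma_p^\theta$. Its class is locally constant in $\theta$.

When $e^{i\theta}$ crosses a Stokes ray $\ell$ counterclockwise, the column of thimbles is multiplied by an integer matrix $S_\ell$. By the Picard--Lefschetz formula \cite{AGV}, $S_\ell-1$ has nonzero $(p,q)$ entry only if $\ell_{pq}=\ell$. So $S_\ell$ is unitriangular in a suitable order. It is a product of elementary matrices $1+mE_{pq}$, with $m\in\Z$ and $\ell_{pq}=\ell$.

Choose such a factorization. Replace $\ell$ by distinct nearby rays, one for each factor, ordered so that crossing all of them gives $S_\ell$. We obtain a finite set of \emph{edges} $e$. Each edge has a source $p_e$, a target $q_e$, an integer $m_e$ and an outward oriented ray $\ell_e$. These data are the same for $f$ and $rf$, and they do not depend on $g$.

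For independent variables $u,v\in\C^\mu$, with $v$ near $\bar u$, put
$$
\xi_e(z)=\exp\Big(\frac{u_{q_e}-u_{p_e}}z+z(v_{q_e}-v_{p_e})\Big).
$$
This function decays exponentially at both ends of $\ell_e$. Define $K$ on $\bigoplus_eL^2(\ell_e)$ by
$$
(K\phi)_e(z)=\sum_{e':\,p_{e'}=q_e}\frac{m_{e'}}{2\pi i}\int_{\ell_{e'}}\frac{\xi_e(z)^{1/2}\xi_{e'}(z')^{1/2}}{z'-z}\,\phi_{e'}(z')\,dz'.
$$
In the variables $\log|z|$ and $\log|z'|$, the kernel is a Schwartz function. So $K$ is of trace class and holomorphic in $(u,v)$. Its trace norm at $(ru,r\bar u)$ tends to $0$ as $r\to\infty$. Put
$$
\tau(u,v)=\det(1-K)^{-1},\qquad\tau(f)=\tau(u,\bar u).
$$

Suppose that the $u_p$ are distinct and that no three are collinear. Then there is one edge for each ordered pair, and $m_{pq}$ is the $(p,q)$ entry of $S_{\ell_{pq}}$. By Cauchy's theorem the rays can be moved back to the $\ell_{pq}$ without changing the determinant. This gives \eqref{eq:Kintro}.

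\subsection{The Riemann--Hilbert problem}

We seek a $\mu\times\mu$ matrix $Y(z)$, holomorphic off the rays $\ell_e$ and continuous up to them, such that
\begin{equation}\label{eq:RH}
Y_+=(1+m_e\xi_eE_{p_eq_e})Y_-\ \text{ on }\ell_e,\qquad Y(0)\text{ exists},\qquad Y(\infty)=1.
\end{equation}
Here $+$ denotes the counterclockwise side. By the theorems of Plemelj and Liouville, this is equivalent to the following system for the rows of $Y$:
\begin{equation}\label{eq:int}
Y_p(z)=\mathbf e_p+\sum_{e:\,p_e=p}\frac{m_e}{2\pi i}\int_{\ell_e}\frac{\xi_e(z')Y_{q_e}(z')}{z'-z}\,dz'.
\end{equation}
For $\phi_e=\xi_e^{1/2}Y_{q_e}|_{\ell_e}$, the system reads $(1-K)\phi=(\xi_e^{1/2}\mathbf e_{q_e})_e$. So if $\det(1-K)\ne0$, there is a unique solution. It has $\det Y=1$, and it has an asymptotic power series at $0$. Put $G=Y(0)$.

\begin{lm}\label{lm:tau}
Where $\det(1-K)\ne0$,
\begin{equation}\label{eq:dtau}
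\frac{\pat\log\tau}{\pat u_p}=\big(Y'(0)Y(0)^{-1}\big)_{pp},\qquad\frac{\pat^2\log\tau}{\pat u_p\pat v_q}=G_{pq}(G^{-1})_{qp}-\delta_{pq}.
\end{equation}
\end{lm}

\begin{proof}
Multiply all $m_e$ by a complex parameter. Both sides are meromorphic in it, so we may assume that it is small and expand in series. A \emph{path} is a sequence of edges $e_1,\dots,e_k$, $k\geq1$, with $q_{e_i}=p_{e_{i+1}}$. For a function $h(z_1,z_k)$, let $\langle h\rangle$ be the matrix with entries
$$
\langle h\rangle_{pq}=\sum_{\text{paths from $p$ to $q$}}\ \int h(z_1,z_k)\prod_{i<k}\frac1{z_{i+1}-z_i}\prod_{i\le k}\frac{m_{e_i}\xi_{e_i}(z_i)\,dz_i}{2\pi i},
$$
where $z_i\in\ell_{e_i}$. Inserting a factor $z_{i+1}-z_i$ cuts a path into two paths.

Iterating \eqref{eq:int} gives $Y(z)=1+\langle(z_1-z)^{-1}\rangle$. Put $\tilde Y(z')=1+\langle(z'-z_k)^{-1}\rangle$. Since $\sum_{i<k}(z_{i+1}-z_i)=z_k-z_1$,
$$
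Y(z)\tilde Y(z')=1+(z'-z)\Big\langle\frac1{(z_1-z)(z'-z_k)}\Big\rangle.
$$
Hence $\tilde Y=Y^{-1}$, and
\begin{equation}\label{eq:paths}
G=1+\langle z_1^{-1}\rangle,\qquad G^{-1}=1-\langle z_k^{-1}\rangle,\qquad Y'(0)Y(0)^{-1}=\langle z_1^{-1}z_k^{-1}\rangle.
\end{equation}

Next, $\log\tau=\sum_k\Tr K^k/k$ is a sum over closed paths, with the extra factor $(z_1-z_k)^{-1}$. Apply $\pat/\pat u_p$. Each visit to $p$, between edges $e_i$ and $e_{i+1}$, contributes the factor
$$
\frac1{z_i}-\frac1{z_{i+1}}=\frac{z_{i+1}-z_i}{z_iz_{i+1}}.
$$
This opens the closed path at $p$, and the $k$ possible positions cancel the factor $1/k$. So $\pat\log\tau/\pat u_p=\langle z_1^{-1}z_k^{-1}\rangle_{pp}$, which is the first formula.

Now apply $\pat/\pat v_q$. Each interior visit to $q$ contributes $z_i-z_{i+1}$. If $p=q$, the two ends contribute $z_k-z_1$. The result is
$$
-\langle z_1^{-1}\rangle_{pq}\langle z_k^{-1}\rangle_{qp}+\delta_{pq}\langle z_1^{-1}-z_k^{-1}\rangle_{pp}.
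$$
By \eqref{eq:paths}, this is the second formula.
\end{proof}

The first formula is the Jimbo--Miwa--Ueno differential \cite{JMU}, up to sign. The second is the equation for the $tt^*$ tau function in \cite{CV1}, up to the choice of exponent.

\subsection{Periods of harmonic forms}

\begin{prop}\label{prop:periods}
For $v=\bar u$, the problem \eqref{eq:RH} has a solution with $Y(0)=\ev'(\ev'')^{-1}$. Consequently, if $\det(1-K)\neq0$, then
$$
\tr(UU^*)=\tr(uG\bar uG^{-1}).
$$
\end{prop}

\begin{proof}
Let $\alpha\in\Hc$. Then $(\bpat_f+z\pat_f)\alpha=0$. Comparing bidegrees, we see that
$$
\alpha_z=e^{f/z+z\bar f}\sum_kz^k\alpha^{n-k,k}
$$
is closed. We have $\re(z\bar f)=|z|^2\re(f/z)$, and $\alpha$ is bounded. So for $|\arg z-\theta|<\pi/2$ we can define
$$
\Pi_p(z)\alpha=(2\pi z)^{-n/2}\int_{\Gamma_p^\theta}\alpha_z,
$$
using the branch of $z^{1/2}$ that is near $e^{i\theta/2}\R_{>0}$. This is holomorphic in $z$. It is unchanged by $\theta\mapsto\theta+2\pi$, because the orientation and the branch change by the same sign.

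Near $p$ write $y=e^{i\theta/2}\eta$ with $\eta\in\R^n$, and put $z'=ze^{-i\theta}$. On the thimble the exponent of $\alpha_z$ is
$$
u_p/z+z\bar u_p-\tfrac12(z'+1/z')|\eta|^2.
$$
Laplace's method applies both as $z\to0$ and as $z\to\infty$, uniformly on closed subsectors. For $e^{-u_p/z-z\bar u_p}\Pi_p(z)\alpha$ it gives
$$
(1+z'^2)^{-n/2}\sum_kz'^k\big(\alpha_k+o(1)\big),
$$
where the $\alpha_k$ are constants, $\alpha_0=\ev_p'(\alpha)$ and $\alpha_n=\ev''_p(\alpha)$. Thus $e^{-u/z-z\bar u}\Pi(z)$ tends to $\ev'$ at $0$ and to $\ev''$ at $\infty$.

In each sector between Stokes rays, use the thimbles of that sector. In the thin sectors between the displaced rays, multiply by the appropriate partial product of the factors of $S_\ell$. The limits are unchanged, since the $\xi_e$ decay there. Now $\Pi$ jumps by $1+m_eE_{p_eq_e}$ across $\ell_e$. Hence
$$
Y(z)=e^{-u/z-z\bar u}\,\Pi(z)(\ev'')^{-1}
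$$
solves \eqref{eq:RH}. The trace formula follows from uniqueness and Lemma \ref{lm:hodge}.
\end{proof}

\section{The torsion formula}\label{sec:main}

\subsection{Proof of Theorem \ref{thm:main}}

Let $r_0\ge1$ be the least number such that the determinant for $rf$ is nonzero for all $r>r_0$. On $(r_0,\infty)$, take the branch of $\log\tau(rf)$ that tends to $0$ at infinity.

Rescaling $z$ shows that $\tau(r_1u,r_2\bar u)$ depends only on $r_1r_2$. So Lemma \ref{lm:tau} and Proposition \ref{prop:periods}, applied to $rf$, give
\begin{equation}\label{eq:odetau}
(r\pat_r)^2\log\tau(rf)=4r^2\Big(\tr(U_rU_r^*)-\sum_p|u_p|^2\Big)\qquad(r>r_0).
\end{equation}
Consider
$$
d(r)=(-1)^n\log\T(rf)-\log\tau(rf)-n\mu\zeta'(-1)-\frac1{12}\sum_p\log\big|\det\nabla d(rf)(p)\big|_g.
$$
By \eqref{eq:odetau} and Proposition \ref{prop:ode}, $(r\pat_r)^2d$ is a polynomial in $r$. So $d$ is the sum of a polynomial in $r$ and a polynomial in $\log r$. By Proposition \ref{prop:limit}, $d(r)\to0$ as $r\to\infty$. Hence $d=0$ on $(r_0,\infty)$.

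The torsion is continuous and positive at $r_0$. So $\tau(rf)$ stays bounded as $r\to r_0$, and the determinant is nonzero at $r_0$. By minimality $r_0=1$. Letting $r\to1$ proves the formula, and shows that $\tau(f)>0$.

Finally, $U_r$ has eigenvalues $u_p$. By Schur's inequality, the right side of \eqref{eq:odetau} is nonnegative. Thus $\log\tau(rf)$ is a convex function of $\log r$ that tends to $0$ at infinity. So it is nonnegative, and $\det(1-K)\le1$.\qed

\medskip
In particular, $\det(1-K)$ is independent of the choices made in Section \ref{sec:tau}. Since $K$ does not involve the metric, we also obtain the following.

\begin{crl}\label{crl:metric}
If $f$ is Morse and both $g$ and $g'$ are admissible, then
$$
\log\T(X,g',f)-\log\T(X,g,f)=\frac{(-1)^{n+1}}{12}\sum_p\log\frac{dv_{g'}}{dv_g}(p).
$$
If $X$ carries a holomorphic volume form $\Omega$, then $\T^{(-1)^n}\prod_p|\Omega(p)|_g^{-1/6}$ is independent of $g$.
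\end{crl}

\begin{ex}
Let $f=r(x+1/x)$ on $\C^*$. The critical values are $\pm2r$, and the two soliton numbers are $\pm2$. Their signs are opposite, because $\det(1-K)\le1$. We get
$$
\T(f)=e^{-2\zeta'(-1)}(4r)^{-1/6}\det\big(1-\pi^{-2}K_0^2\big),\qquad K_0(y,y')=\frac{e^{-2r(y+1/y+y'+1/y')}}{y+y'},
$$
where $K_0$ acts on $L^2(\R_{>0})$. This is the Painlev\'e III kernel of the Ising model \cite{MTW}.
\end{ex}

\subsection{Flat metrics}

For flat metrics the local term of Remark \ref{rem:FF} is explicit.

\begin{lm}\label{lm:flat}
Consider the systems (1) and (3) of Example \ref{ex:adm}. Let $\omega_i(x)$ be the singular values of $\nabla df(x)$. Then
$$
\Fsc(t)=\frac{(-1)^{n-1}t^{n-2}}{(2\pi)^n}\int_Xe^{-tV}\sum_i\prod_{j\ne i}\omega_j^2\,dv_g+(-1)^n\frac{n\mu}{12}.
$$
\end{lm}

\begin{proof}
Each term of $\beta_i$ is a product of factors $\sqrt s\,\nabla^jL$, of order $j+1$, and $s\nabla^jV$, of order $j\ge1$. The orders add up to $i$, and the derivative indices are contracted in pairs.

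The endomorphisms of the exterior algebra form a Clifford algebra on $4n$ generators. The supertrace vanishes below the top degree, and $N-n$ and $\nabla^jL$ are quadratic \cite[Section 3]{FF}. So $\str((N-n)^2\,\cdot\,)$ kills products of fewer than $2n-2$ factors $\nabla^jL$. On products of exactly $2n-2$ such factors, it is symmetric in them. It also kills products of an odd number of them, since conjugation by $(-1)^k$ on $(k,l)$-forms changes the sign of $L$.

Hence only $F_{2n-2}$ and $F_{2n}$ can be nonzero, and the first involves only $L^{2n-2}$. The second involves $L^{2n}$ and terms with $2n-2$ factors and two derivatives. By the symmetry, the latter can be computed as if $\mathcal V=sV+\sqrt{st}\,L$ were a scalar potential. The two-derivative term is then a combination of $e^{-\mathcal V}\tr\nabla^2\mathcal V$ and $e^{-\mathcal V}|\nabla\mathcal V|^2$. After integration by parts only the first remains. Now $L$ is harmonic, and $\tr\nabla^2V$ is a multiple of $|\nabla df|^2$. Therefore
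$$
F_{2n-2}(s)=s^{n-1}\int_Xe^{-sV}P_1(\nabla df)\,dv_g,\qquad F_{2n}(s)=s^n\int_Xe^{-sV}P_2(\nabla df)\,dv_g,
$$
with universal polynomials $P_1,P_2$.

Taking $f$ quadratic and comparing with \eqref{eq:osc}, we find
$$
(2\pi)^nP_1=(-1)^{n-1}\sum_i\prod_{j\ne i}\omega_j^2,\qquad(2\pi)^nP_2=(-1)^n\frac n{12}\prod_i\omega_i^2.
$$
In flat coordinates the gradient map $X\to\C^n$ is proper of degree $\mu$. Changing variables by it gives $F_{2n}=(-1)^nn\mu/12$.
\end{proof}

\begin{crl}\label{crl:hom}
Let $f_0$ be a homogeneous polynomial of degree $d\geq2$ on Euclidean $\C^n$ with an isolated critical point. Let $f$ be a Morse function such that $\deg(f-f_0)<d$. Then the Fan--Fang torsion of $f_0$ is given by
$$
T^2(f_0)^{(-1)^n}=e^{n\mu\zeta'(-1)}\prod_p|\det\nabla df(p)|^{1/12}\ \lim_{r\to0}r^{\frac{n\mu(d-2)}{12d}}\,\tau(rf).
$$
\end{crl}

\begin{proof}
Put $f_\delta(x)=\delta^df(x/\delta)$ for $0<\delta\le1$. Its critical values are $\delta^du_p$, and its Hessians are those of $f$ multiplied by $\delta^{d-2}$. By Theorem \ref{thm:main} and Remark \ref{rem:FF}, it suffices to show that $\T(f_\delta)\to\T(f_0)$ as $\delta\to0$.

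We use dominated convergence in \eqref{eq:T}. The constants in Definition \ref{df:adm} are uniform for $\delta\in[0,1]$. So $F$ and $\Fsc$ converge for each $t$, and $|F-\Fsc|\le Ct^{1/4}$ uniformly on $(0,1]$. By Lemma \ref{lm:hodge} and continuity of the eigenvalues, $F$ decays exponentially, uniformly in $\delta$. By Lemma \ref{lm:flat}, $c_{2n}$ is independent of $\delta$, and $\Fsc-c_{2n}=t^{-1}F_{2n-2}(t;f_\delta)$.

By scaling,
$$
F_{2n-2}(t;f_\delta)=\delta^2F_{2n-2}(\delta^{2d-2}t;f).
$$
Taking $t=1$ shows that $|F_{2n-2}(s;f)|\le Cs^{-1/(d-1)}$ for $s\le1$. By \eqref{eq:laplace}, the same bound holds for $s\ge1$. Hence $|F_{2n-2}(t;f_\delta)|\le Ct^{-1/(d-1)}$, uniformly in $\delta$. This completes the domination on $[1,\infty)$.
\end{proof}

\section{Genus one mirror symmetry}\label{sec:mirror}

\subsection{The mirror family}

Let $M$ be a smooth projective toric variety of dimension $n$ with $-K_M$ nef. Let $b_i\in\Z^n$ be the generators of the rays of its fan, and let $D_i$ be the toric divisors. Put $H=H^*(M,\C)$ and $\gr=\frac12(\deg-n)$, and let $*$ be the quantum product at $\bt\in H^2(M,\C)$. We work on the domain
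$$
\mathcal N=\{\bt:\re\langle\bt,\beta\rangle<-C\text{ for all effective }\beta\ne0\},
$$
with $C$ large.

The mirror of $M$ is $f_\bt=\sum_iy_ix^{b_i}$ on $(\C^*)^n$. Here $\prod_iy_i^{D_i\cdot\beta}=q^\beta$, and $q=q(\bt)$ is the inverse mirror map. We use the flat metric of Example \ref{ex:adm}(3). We need two known results.

\medskip\noindent
\textbf{(M)} \emph{The genus zero mirror theorem} (\cite{Gi1}; \cite[Section 3 and Proposition 4.8]{Ir1}). For $\bt\in\mathcal N$, the polynomial $f_\bt$ is convenient and nondegenerate, and it is Morse for generic $\bt$. The groups $H_n((\C^*)^n,\re(f_\bt/z)\ll0;\Z)$ form a local system of rank $\mu=\dim H$. There are Laurent polynomials $\phi_a$, linear in $a\in H$, polynomial in $z$ and holomorphic in $q$, with $\phi_1=1$. At $z=0$ they give a basis of the Jacobian ring. For a locally constant basis of cycles $\Gamma_p$, the matrix
$$
\Phi_\bt(z)_{p,a}=(2\pi z)^{-n/2}\int_{\Gamma_p}e^{f_\bt/z}\phi_a\,\frac{dx_1\cdots dx_n}{x_1\cdots x_n}
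$$
is an invertible solution of the quantum differential equations
\begin{equation}\label{eq:qde}
z\pat_b\Phi=\Phi\cdot(b\,*)\quad(b\in H^2),\qquad z\pat_z\Phi=\Phi\cdot(\gr-z^{-1}c_1*).
\end{equation}

\medskip\noindent
\textbf{(G)} \emph{The genus one formula} (\cite{Gi2,DZ,Te}; for convergence see \cite{CI1}). Suppose that $c_1*$ has distinct eigenvalues $u_p$. Then \eqref{eq:qde} has a formal solution
$$
e^{u/z}(1+zR_1+\cdots)\Psi,\qquad\Psi:H\xrightarrow{\ \sim\ }\C^\mu.
$$
It is unique up to a constant diagonal factor on the left, and
$$
dF_1^M=\sum_p\Big(-\frac1{24}\,d\log(\Psi1)_p+\frac12(R_1)_{pp}\,du_p\Big).
$$

\medskip
The standard fundamental solution $\mathsf S(\bt,z)$ is holomorphic and invertible for $z\in\IP^1\setminus\{0\}$. It equals $e^{\bt/z}$ times a power series in the $e^{\langle\bt,\beta\rangle}$ with constant term $1$. Every invertible solution of \eqref{eq:qde} has the form
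\begin{equation}\label{eq:C}
\Phi_\bt(z)=\mathcal C\,z^{-c_1}z^{\gr}\,\mathsf S(\bt,z),
\end{equation}
with $\mathcal C$ constant and invertible. See \cite[Section 2.3]{Ir1}, where $\mathsf S$ is denoted by $L^{-1}$.

For generic $\bt$ the critical values are distinct. Indeed, $\pat u_p/\pat y_i$ is the value of $x^{b_i}$ at $p$, and the $b_i$ generate $\Z^n$. Let $\mathcal U\subset\mathcal N$ be the dense open set where $f_\bt$ is Morse, its critical values are distinct, and the pattern of coincidences among the Stokes rays is locally constant.

\subsection{Proof of Theorem \ref{thm:mirror}}

\emph{Step 1: complexification.} Near a point of $\mathcal U$, the edges, the integers $m_e$ and the rays $\ell_e$ can be kept fixed. So Theorem \ref{thm:main} shows that $\T(f_\bt)$ is real analytic on $\mathcal U$.

Let $h_p$ be the Hessian determinant of $f_\bt$ at $p$ in the coordinates $\log x_i$. Then $|\det\nabla df_\bt(p)|=2^n|h_p|$. For $\bt'$ near $\bt$, put $u=u(\bt)$ and $v=\overline{u(\bt')}$, and let $Y$ solve \eqref{eq:RH}. By Theorem \ref{thm:main} and Lemma \ref{lm:tau}, the holomorphic extension of $\pat\log\T$ off the diagonal is
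\begin{equation}\label{eq:dT}
(-1)^n(\pat\log\T)(\bt,\bar\bt')=\sum_p\Big(\frac1{24}\,d\log h_p+\big(Y'(0)Y(0)^{-1}\big)_{pp}\,du_p\Big).
\end{equation}

\emph{Step 2: Birkhoff factorization.} Take the cycles in $\Phi_\bt$ to be the sectorial bases used in the proof of Proposition \ref{prop:periods}. Then $\Phi_\bt$ jumps by $1+m_eE_{p_eq_e}$ across $\ell_e$. By stationary phase, as $z\to0$,
$$
e^{-u/z}\Phi_\bt\sim(1+zR_1+\cdots)\Psi,\qquad(\Psi1)_p^{-2}=(-1)^nh_p.
$$
This is a formal solution as in (G). Moreover $\Psi(b\,*)\Psi^{-1}=\pat_bu$, by \eqref{eq:qde}.

Put $\Phi^c_{\bt'}(z)=\overline{\Phi_{\bt'}(1/\bar z)}$. It has the same jumps, because the $m_e$ are real and $1/\bar z$ has the same argument as $z$. Also $e^{-zv}\Phi^c_{\bt'}$ has an invertible limit at $\infty$. The matrix $e^{u/z+zv}Y$ has these jumps too. Therefore
$$
B_+=\Phi_\bt^{-1}e^{u/z+zv}Y,\qquad B_-=(\Phi_{\bt'}^c)^{-1}e^{u/z+zv}Y
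$$
are holomorphic and invertible on $\C$ and on $\IP^1\setminus\{0\}$ respectively. So they give the Birkhoff factorization
$$
\mathcal L:=\Phi_\bt^{-1}\Phi_{\bt'}^c=B_+B_-^{-1}.
$$
Write $B_+=(1+zB_1+\cdots)B_+(0)$. Comparing first order terms in $e^{zv}Y=e^{-u/z}\Phi_\bt B_+$, we get
$$
v+Y'(0)Y(0)^{-1}=R_1+\Psi B_1\Psi^{-1}.
$$
Together with \eqref{eq:dT} and (G), this gives
\begin{equation}\label{eq:varpi}
(-1)^n(\pat\log\T)(\bt,\bar\bt')=2\,dF_1^M(\bt)+\tr\big(B_1\cdot(d\bt\,*)\big)-\sum_p\overline{u_p(\bt')}\,du_p.
\end{equation}

The loop $\mathcal L$ does not depend on the integral basis of cycles, and it is holomorphic in $(\bt,\bar\bt')$ for all $\bt'\in\mathcal N$. The matrix $B_1$ is determined by $\mathcal L$ and depends meromorphically on it \cite[Chapter 8]{PS}. So \eqref{eq:varpi} provides the analytic continuation in $\bar\bt'$ that is meant in the theorem. Only the last term is multivalued.

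Now let $\bt'=\bt-\lambda\omega$ with $\lambda\to+\infty$. The $u_p(\bt')$ are the eigenvalues of $c_1*$ at $\bt'$, and this operator tends to the nilpotent operator $c_1\cup$. So every branch of the last term tends to $0$. It remains to prove that $B_1\to0$.

\emph{Step 3: the large radius limit.} Use \eqref{eq:C} with a fixed integral basis, and put $\kappa=\mathcal C^{-1}\bar{\mathcal C}$. For $b\in H^2(M,\Z)$, the translation $\bt\mapsto\bt+2\pi ib$ preserves $f_\bt$ and the $\phi_a$. So it multiplies $\Phi_\bt$ on the left by an integer matrix. By \eqref{eq:C}, this matrix is $\mathcal Ce^{2\pi ib}\mathcal C^{-1}$. Taking its nilpotent logarithm, we see that $\mathcal C(ib)\mathcal C^{-1}$ is real. That is, $\kappa b=-b\kappa$. It follows that $z^{c_1}\kappa z^{c_1}=\kappa$.

Since $H$ is generated by $H^2$, the map $\kappa$ also preserves each subspace $H^{\ge2k}$. So $z^{-\gr}\kappa z^{\gr}$ is holomorphic and invertible on $\IP^1\setminus\{0\}$. Using $z^{-2\gr}e^{z\bar\bt'}=e^{\bar\bt'/z}z^{-2\gr}$, we obtain, uniformly on an annulus around $|z|=1$,
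$$
\mathcal L=g_-(z)\,e^{-\lambda\omega/z}z^{-2\gr}\big(1+O(e^{-c\lambda})\big),\qquad g_-=\mathsf S(\bt,z)^{-1}(z^{-\gr}\kappa z^{\gr})\,e^{\bar\bt/z}.
$$
The loop $g_-$ is independent of $\lambda$, and it is holomorphic and invertible on $\IP^1\setminus\{0\}$.

By the hard Lefschetz theorem, $\omega$ and $2\gr$ extend to an $\mathfrak{sl}_2$-triple $(\omega,2\gr,\Lambda)$. Put $k_\lambda=e^{z\Lambda/\lambda}e^{-\lambda\omega/z}z^{-2\gr}$. This is the image, under the resulting representation of $SL_2$, of
$$
\begin{pmatrix}1&z/\lambda\\0&1\end{pmatrix}\begin{pmatrix}1&0\\-\lambda/z&1\end{pmatrix}\begin{pmatrix}z&0\\0&1/z\end{pmatrix}=\begin{pmatrix}0&1/\lambda\\-\lambda&1/z\end{pmatrix}.
$$
So $k_\lambda$ is holomorphic and invertible on $\IP^1\setminus\{0\}$, and $k_\lambda^{\pm1}$ grows at most polynomially in $\lambda$ on the annulus. Hence
$$
\mathcal L\,(g_-k_\lambda)^{-1}=g_-\,e^{-z\Lambda/\lambda}\,k_\lambda\big(1+O(e^{-c\lambda})\big)k_\lambda^{-1}\,g_-^{-1}\longrightarrow1
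$$
uniformly on the annulus. Right multiplication by $(g_-k_\lambda)^{-1}$ does not change $B_1$. The Birkhoff factorization exists and is continuous near the identity. Therefore $B_1\to0$, and the theorem follows from \eqref{eq:varpi}.\qed

\end{document}
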